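\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\gm}{\mathsf g}
\newcommand{\hm}{\mathsf h}
\newcommand{\tm}{\mathsf t}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Linnik's dispersion method and the exponent $6/11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the convolution of two divisor-bounded sequences of lengths $M=X^{1/2-\delta}$ and $N=X^{1/2+\delta}$, the longer one being Siegel--Walfisz. For $0\le\delta<1/22$ we prove that it is equidistributed in a fixed residue class, on average over all moduli up to $N(\log X)^{-B}$. The moduli can thus be as large as $X^{6/11-\varepsilon}$. The exponent of distribution stays above $1/2$ for $0<\delta<1/18$. Fouvry and Radziwi\l\l\ had obtained $\delta<1/112$, and the later improvements of their theorem require $\delta<1/54$. We combine dispersion and amplification with mixing on congruence quotients of $\mathrm{SL}_2(\mathbb R)$. Exceptional eigenvalues cause no loss in the exponents.
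\end{abstract}

\maketitle

\section{Introduction}

By the Bombieri--Vinogradov theorem, the primes up to $X$ are equidistributed on average over the moduli $q\le X^{1/2}(\log X)^{-B}$. Attempts to pass the exponent $1/2$ lead, through combinatorial identities, to the same question for convolutions. Let $\boldsymbol\alpha=(\alpha_m)$ and $\boldsymbol\beta=(\beta_n)$ be supported on $[M,2M]$ and $[N,2N]$, let $X=MN$, and put
\[
E(q,a)=\sum_{mn\equiv a\bmod q}\alpha_m\beta_n-\frac1{\varphi(q)}\sum_{(mn,q)=1}\alpha_m\beta_n .
\]
One wants to prove, for every $A>0$, that
\begin{equation}\label{goal}
\sum_{\substack{q\le Q\\(q,a)=1}}|E(q,a)|\ll X(\log 2X)^{-A}.
\end{equation}
If this holds for fixed $a\neq0$ and $Q=X^{\vartheta-\varepsilon}$, the convolution has \emph{exponent of distribution $\vartheta$ in a weak sense}. Some information on small moduli is necessary. Below, $\tau_k$ is the $k$-fold divisor function.

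\begin{definition}
A sequence $\boldsymbol\beta$ supported on $[N,2N]$ is \emph{Siegel--Walfisz} if, for some fixed $k$ and every $A>0$,
\[
\sum_{\substack{n\in I,\ (n,j)=1\\ n\equiv b\bmod q}}\beta_n-\frac1{\varphi(q)}\sum_{\substack{n\in I\\ (n,qj)=1}}\beta_n\ll_A\tau_k(j)N(\log 2N)^{-A},
\]
uniformly in the interval $I$, in $q,j\ge1$ and in $b$ coprime to $q$.
\end{definition}

For such sequences this is equivalent to the definition in \cite{FR}. Bombieri, Friedlander and Iwaniec \cite[Conjecture 1]{BFI} predict \eqref{goal} up to $Q=X^{1-\varepsilon}$ when the sequences are divisor-bounded, $\boldsymbol\beta$ is Siegel--Walfisz and $M,N\ge X^\varepsilon$.

We study the nearly balanced case $M=X^{1/2-\delta}$, $N=X^{1/2+\delta}$. Assuming Hooley's conjecture $R^\star$, Fouvry \cite[Th\'eor\`eme 1]{Fo} reached $Q=NX^{-\varepsilon}$ for $\delta<1/14$. The first unconditional result is due to Fouvry and Radziwi\l\l\ \cite[Theorem 1.1]{FR}. For $1\le|a|\le X$ they handle the moduli in $[Q,2Q]$ when
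\[
N^{56/23}X^{-17/23+\varepsilon}\le Q\le NX^{-\varepsilon},
\]
which gives \eqref{goal} with $Q=NX^{-\varepsilon}$ for $\delta<1/112$. Wright \cite{Wr} replaced the lower limit by $N^{34}X^{-17+\varepsilon}$, giving $\delta<1/68$. Dong, Robles and Zeindler \cite[Theorem 1.5]{DRZ} replaced it by the condition $|a|^6N^{35}\le X^{14-\varepsilon}Q^8$, and they observed that Wright's argument allows $Q^5N^{28}\le X^{17-\varepsilon}$. In all these results, moduli beyond $X^{1/2}$ are reached only if $N<X^{14/27}$, that is $\delta<1/54$.

\begin{theorem}\label{main}
Let $k\ge1$, $\varepsilon>0$ and $A>0$. There is $B=B(A,k)$ with the following property. Let $X=MN$ with $X^{1/2}\le N\le X^{5/9}$. Let $\boldsymbol\alpha$, $\boldsymbol\beta$ be complex sequences supported on $[M,2M]$, $[N,2N]$, with $|\alpha_m|\le\tau_k(m)$ and $|\beta_n|\le\tau_k(n)$, and let $\boldsymbol\beta$ be Siegel--Walfisz. Then \eqref{goal} holds uniformly for $1\le|a|\le X$ and $Q\le N(\log2X)^{-B}$, under either of the conditions
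\[
\text{\rm(i)}\quad \Bigl(1+\frac{|a|}M\Bigr)Q^2N^9\le X^{6-\varepsilon},
\qquad\qquad
\text{\rm(ii)}\quad Q^8N^{23}\le X^{16-\varepsilon}.
\]
\end{theorem}

The main case is (i). Uniformly for $1\le|a|\le M$, it gives the exponent of distribution
\[
\frac12+\delta\quad\text{for }0\le\delta\le\frac1{22},
\qquad
\frac34-\frac{9\delta}2>\frac12\quad\text{for }\frac1{22}\le\delta<\frac1{18}.
\]
The largest value is $6/11=0.545\ldots$, against $14/27=0.518\ldots$ in \cite{DRZ}. Condition (i) contains the range of \cite{DRZ}. Condition (ii) serves for very large residues. It contains the ranges of \cite{FR} and \cite{Wr}, including the refined one, for all $|a|\le X$.

The earlier unconditional results rest on bounds for trilinear forms with Kloosterman fractions, which originate with Duke, Friedlander and Iwaniec \cite{DFI} and Bettin and Chandee \cite{BC}. Stronger bounds were recently proved by Pascadi \cite{Pa}, who applies them to unbalanced convolutions and reaches the exponent $207/389=0.532\ldots$. With $H\le N^{1/14}$ numerators he saves a factor $N^{1/12}H^{1/3}$. Our problem requires a saving of $H=Q/M$, so even without the restriction on $H$ this would stop at $8/15=0.533\ldots$.

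We begin with the dispersion of \cite{Fo,FR}. We then use the amplifier of \cite{DFI}, and a second application of Cauchy's inequality arranged as in \cite{BC,Pa}. The resulting sum over $\mathrm{SL}_2(\ZZ)$ is bounded, with a small power saving, by the geometric mean of two positive counts. This device comes from Grimmelt and Merikoski \cite{GM}, and the idea of replacing eigenvalue bounds by counting goes back to Sarnak and Xue \cite{SX}. One count (Lemma \ref{countB}) is a geometric counterpart of Pascadi's large sieve with an average over the level. The other (Lemma \ref{countA}) is the main new ingredient. It treats all the numerators together, a possibility raised but not pursued in \cite[\S1.3]{Pa}. We also keep the complementary divisor of $q$ inside both applications of Cauchy's inequality, which matters when $Q$ is well below $N$.

We do not reach the conditional value $1/14$, and we obtain nothing for $Q>N$. In particular the conjecture remains open for exactly balanced convolutions.

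The application to the Titchmarsh divisor problem, given in \cite{FR} for $\delta<1/112$, extends as follows.

\begin{corollary}\label{cor}
Fix $0<\delta<1/18$, let $M=X^{1/2-\delta}$ and $N=X^{1/2+\delta}$ with $X\ge2$, and let $\boldsymbol\alpha,\boldsymbol\beta$ be as in Theorem \ref{main}. For every $A>0$,
\[
\sum_{m,n}\alpha_m\beta_n\tau_2(mn-1)=2\sum_{q\ge1}\frac1{\varphi(q)}\sum_{\substack{mn>q^2\\(mn,q)=1}}\alpha_m\beta_n+O\bigl(X(\log X)^{-A}\bigr).
\]
\end{corollary}

\section{Conventions and lemmas}

\subsection{Conventions}
We suppose $X$ large and write $\LL=\log2X$ and $e(t)=e^{2\pi it}$. The notation $n\sim N$ means $N\le n\le2N$. The letter $\eta$ is an arbitrarily small positive number, not always the same. The divisor bound is applied only to nonzero integers of size $X^{O(1)}$. We fix a smooth function $0\le\psi\le1$, supported in $[1/2,5/2]$ and equal to $1$ on $[1,2]$.

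The function
\[
w(t)=\frac{\sin^2\pi t}{t^2}+\frac{\cos^2\pi t}{(t-1/2)^2}
\]
satisfies $|w'(t)|\ll w(t)\asymp(1+|t|)^{-2}$, and its Fourier transform $\hat w$ is supported in $[-1,1]$. For $H\ge1$ put
\[
\kappa(t)=H\sum_{j\in\ZZ}w(H(t+j))=\sum_{|h|\le H}\hat w(h/H)e(ht),
\qquad \kappa_0=\kappa-\hat w(0),\qquad\kappa_+=1+\kappa .
\]
Then $\kappa(t)\asymp H(1+H\|t\|)^{-2}$, where $\|t\|$ is the distance to $\ZZ$, and $|\kappa_0|\ll\kappa_+$. For $u\ll1/H$ we have
\begin{equation}\label{lip}
\kappa_+(t+u)\asymp\kappa_+(t),\qquad \kappa_0(t+u)=\kappa_0(t)+O\bigl(H|u|\kappa_+(t)\bigr).
\end{equation}

Let $G=\mathrm{SL}_2(\mathbb R)$, $\Gamma=\mathrm{SL}_2(\ZZ)$, $\mathsf n(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\Gamma_\infty=\mathsf n(\ZZ)$. The bottom row of $\gamma\in\Gamma$ is always denoted by $(x,y)$, and $\|\gamma\|$ is the largest absolute value of an entry. Hyperbolic area on the upper half-plane is denoted by $\operatorname{vol}$.

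\subsection{Lemmas}
The first lemma contains the Barban--Davenport--Halberstam and Bombieri--Vinogradov theorems for general sequences; see \cite[Theorem 0]{BFI}. Put
\[
D(q,b)=\sum_{n\equiv b\bmod q}\beta_n-\frac1{\varphi(q)}\sum_{(n,q)=1}\beta_n .
\]

\begin{lemma}\label{LS}
Let $M,N,\boldsymbol\alpha,\boldsymbol\beta$ be as in Theorem \ref{main}. For every $A>0$ there is $B_1=B_1(A,k)>0$ such that
\[
\sum_{q\le N\LL^{-B_1}}\ \sum_{\substack{b\bmod q\\(b,q)=1}}|D(q,b)|^2\ll N^2\LL^{-A},
\qquad
\sum_{q\le X^{1/2}\LL^{-B_1}}\max_{(a,q)=1}|E(q,a)|\ll X\LL^{-A}.
\]
\end{lemma}

The next lemma follows from Weil's bound by completion; see \cite[Corollary 11.12 and \S12.2]{IK}.

\begin{lemma}\label{weil}
Let $c\ge1$ and $b$ be integers. Let $\mathcal I$ be an arithmetic progression with $O(c)$ terms and difference coprime to $c$. Then
\[
\sum_{y\in\mathcal I,\ (y,c)=1}e(b\overline y/c)\ll c^{1/2+\eta}(b,c)^{1/2}.
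\]
\end{lemma}

We shall average this bound as follows. Let $b,j$ be nonzero integers of size $X^{O(1)}$, and write $n=sn^*$ with $s\mid j^\infty$ and $(n^*,j)=1$. Then
\begin{equation}\label{avg}
\sum_{n\le Y}s\,(n^*)^{1/2}(b,n^*)^{1/2}\le\tau_2(|b|)Y^{3/2}\sum_{s\mid j^\infty}s^{-1/2}\ll Y^{3/2}X^\eta .
\end{equation}

Our only spectral input is a uniform rate of mixing. Let $\partial$ denote differentiation along the right action of $\mathrm{SO}(2)$.

\begin{lemma}\label{mix}
Let $\Gamma'\subset\Gamma$ be a congruence subgroup. Let $P_1,P_2$ be smooth compactly supported functions on $\Gamma'\backslash G$, with $\int P_1=0$. For $T\ge1$ and $\tm=\operatorname{diag}(T^{-1},T)$ we have, with an absolute constant,
\[
\int_{\Gamma'\backslash G}P_1(\gm\tm)P_2(\gm)\,d\gm\ll T^{-1/3}\prod_{i=1}^2\bigl(\|P_i\|_2+\|\partial P_i\|_2\bigr).
\]
\end{lemma}

\begin{proof}
By Selberg's bound $3/16$ for the first eigenvalue \cite{Se}, the orthogonal complement of the constants is a strongly $L^{4+\eta}$ representation. By \cite[Corollary, p.~108]{CHH}, a matrix coefficient at $\tm$ of two unit eigenvectors of $\mathrm{SO}(2)$ is therefore at most $\Xi(\tm)^{1/2}$. Here $\Xi(\tm)\ll T^{-1}\log2T$ is Harish-Chandra's function. Decompose $P_i$ into such eigenvectors. By Cauchy's inequality the sum of their norms is $\ll\|P_i\|_2+\|\partial P_i\|_2$.
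\end{proof}

We deduce the estimate that replaces bounds for Kloosterman fractions. Let $\Omega=\Gamma\omega_0$ be a finite $\Gamma$-set, the stabilizer $\Gamma'$ of $\omega_0$ being a congruence subgroup. Let $C_1,C_2\ge1$, $T\ge10$ and $C=C_1C_2T$. Consider smooth functions $\Phi$, $\Phi^*\ge0$ on $\mathbb R\times\Omega$ and $\Psi$ on $\mathbb R^2$, subject to the following conditions.
\begin{itemize}
\item[(a)] $\Phi$ and $\Phi^*$ are invariant under $(\xi,\omega)\mapsto(\xi+1,\mathsf n(1)\omega)$, and $\sum_\omega\int_0^1\Phi(\xi,\omega)\,d\xi=0$.
\item[(b)] $|\Phi|+C_1^{-2}|\partial_\xi\Phi|\ll\Phi^*$, and $\Phi^*(\xi',\omega)\ll\Phi^*(\xi,\omega)$ when $|\xi-\xi'|\le C_1^{-2}$.
\item[(c)] $\Psi(x,\zeta)$ is supported in $[C/2,5C/2]\times[0,5]$, and $|\Psi|+|x\partial_x\Psi|+C_2^{-2}|\partial_\zeta\Psi|\ll1$.
\end{itemize}
Let $\mathcal R(\gamma)$ be the set of $z$ with $0\le\Re z<1$ for which $C_1^2\Im z$ and $C_1^2\Im\gamma z$ both lie in $[1/20,20]$. With a large absolute constant $c_0$, put
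\begin{align*}
\mathcal A&=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\int_{\mathcal R(\gamma)}\sum_{\omega\in\Omega}\Phi^*(\Re z,\omega)\,\Phi^*(\Re\gamma z,\gamma\omega)\,d\!\operatorname{vol}(z),\\
\mathcal B&=C_2^2\sum_{\gamma\in\Gamma',\ \|\gamma\|\le c_0C_2^2}\|\gamma\|^{-1}.
\end{align*}

\begin{lemma}\label{key}
Under {\rm(a)--(c)} we have
\begin{align*}
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Phi^*(\gamma\infty,\gamma\omega_0)\,|\Psi(x,y/x)|&\ll T^2(\mathcal{AB})^{1/2},\\
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Phi(\gamma\infty,\gamma\omega_0)\,\Psi(x,y/x)&\ll T^{2-1/9}(\mathcal{AB})^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Fix a smooth $\chi\ge0$ of integral $1$ supported in $[-1,1]$, and let $J=T^{1/9}$. If $\gm\in G$ has bottom row $(x_1,y_1)$ with $x_1>0$, put
\[
F_1(\gm,\omega)=\Phi(\gm\infty,\omega)\,J\chi\bigl(J\log(x_1/C_1)\bigr)\chi(y_1/x_1).
\]
If $\hm=\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)\left(\begin{smallmatrix}s&0\\0&1/s\end{smallmatrix}\right)\mathsf n(\zeta)$ with $s>0$, put $F_2(\hm)=\Psi(sC_1T,\zeta)\chi(u)$. Extend both functions by zero. We take $d\hm=s\,ds\,du\,d\zeta$ as Haar measure. The series
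\[
P_1(\gm)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}F_1(\gamma\gm,\gamma\omega_0),
\qquad
P_2(\gm)=\sum_{\gamma\in\Gamma'}F_2\bigl((\gamma\gm)^{-1}\bigr)
\]
are smooth and compactly supported on $\Gamma'\backslash G=\Gamma\backslash(G\times\Omega)$. Haar measure is proportional to $d(\gm\infty)\,dx_1dy_1$, so unfolding and (a) give $\int P_1=0$. Unfolding $P_2$ gives
\begin{equation}\label{unfold}
\int_{\Gamma'\backslash G}P_1(\gm\tm)P_2(\gm)\,d\gm=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}I(\gamma),
\qquad I(\gamma)=\int_GF_1(\gamma\hm^{-1}\tm,\gamma\omega_0)F_2(\hm)\,d\hm .
\end{equation}

If $x=0$, the bottom row of $\gamma\hm^{-1}\tm$ is proportional to $(-u/T,T)$, so $I(\gamma)=0$. Otherwise replace $\zeta$ by the variable $v=T^2s^2(y/x-\zeta)$. Then $d\hm=T^{-2}s^{-1}ds\,du\,dv$. The matrix $\gamma\hm^{-1}\tm$ has bottom row $\frac{x}{sT}(1-uvT^{-2},\,v)$, and it maps $\infty$ to
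\[
\gamma\infty+\frac{us^2}{x^2(1-uvT^{-2})}.
\]
On the support of the integrand we have $|u|\le1$, $|v|\le2$, $s\asymp C_2$ and $sC_1T=x(1+O(J^{-1}))$. Hence the last point is $\gamma\infty+O((C_1T)^{-2})$, and $\zeta=y/x+O((C_2T)^{-2})$. The product of $J$ and the three factors $\chi$ has integral $1+O(T^{-2})$ against $s^{-1}ds\,du\,dv$, as one sees by integrating first in $s$. By (b) and (c),
\begin{equation}\label{approx}
T^2I(\gamma)=\Phi(\gamma\infty,\gamma\omega_0)\Psi(x,y/x)+O\bigl(J^{-1}\Phi^*(\gamma\infty,\gamma\omega_0)\mathbf 1_{\gamma\in\mathcal G}\bigr),
\end{equation}
where $\mathcal G$ is the set of cosets with $C/10\le x\le10C$ and $|y|\le10x$.

Now introduce the majorants
\[
F_1^*(\gm,\omega)=\Phi^*(\Re\gm i,\omega)\,\mathbf 1_{1/20\le C_1^2\Im\gm i\le20},
\qquad F_2^*(\hm)=\mathbf 1_{\hm^{-1}i\in\mathcal R_2},
\]
where $\mathcal R_2=\{z:\Re z\ll1,\ \Im z\asymp C_2^{-2}\}$ with suitable absolute constants. Let $P_1^*,P_2^*,I^*$ be the corresponding series and integrals. On the support of $F_1$ we have $\Re\gm i=\gm\infty+O(C_1^{-2})$. Under rotation, $\gm\infty$ and $\zeta$ have derivatives $\pm x_1^{-2}$ and $\pm s^{-2}$. Thus
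\begin{equation}\label{sob}
|P_1|+|\partial P_1|\ll J^2P_1^*,\qquad |P_2|+|\partial P_2|\ll P_2^*.
\end{equation}
For $\gamma\in\mathcal G$, the region $|u|,|v|\le1/2$, $1\le sC_1T/x\le2$ shows that $T^2I^*(\gamma)\gg\Phi^*(\gamma\infty,\gamma\omega_0)$. So \eqref{unfold} for the majorants and Cauchy's inequality give
\begin{equation}\label{pos}
\sum_{\gamma\in\mathcal G}\Phi^*(\gamma\infty,\gamma\omega_0)\ll T^2\|P_1^*\|_2\|P_2^*\|_2 .
\end{equation}

Unfolding once more, $\|P_1^*\|_2^2\ll\mathcal A$ and $\|P_2^*\|_2^2\ll\sum_{\gamma\in\Gamma'}\operatorname{vol}(\mathcal R_2\cap\gamma^{-1}\mathcal R_2)$. If $z$ and $\gamma z$ lie in $\mathcal R_2$, then $|xz+y|\asymp1$. This forces $x\ll C_2^2$ and $y\ll1+|x|$, and confines $z$ to a set of area $\ll C_2^2/(1+|x|)$. The same argument for $\gamma^{-1}$, together with $\gamma z\ll1$, gives $\|\gamma\|\ll1+|x|$. Therefore $\|P_2^*\|_2^2\ll\mathcal B$, and \eqref{pos} proves the first assertion.

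By \eqref{unfold}--\eqref{pos} and Lemma \ref{mix}, the second sum is $\ll T^2(J^{-1}+J^2T^{-1/3})(\mathcal{AB})^{1/2}$. This is the required bound.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Beginning of the dispersion}
Take $B_1$ from Lemma \ref{LS} with $A'=2A+k^2+1$ in place of $A$, and let $B=2B_1+1$. By that lemma and a dyadic subdivision, it suffices to prove
\[
\Delta:=\sum_{q\sim Q,\ (q,a)=1}|E(q,a)|\ll X\LL^{-A-1}
\]
when $X^{1/2}\LL^{-B_1}\le Q\le N\LL^{-B}$ and (i) or (ii) holds. Put
\[
H=Q/M,\qquad R=N/Q .
\]
Then $R\ge\LL^B$ and $H\ge R\LL^{-2B_1}\ge1$. The two hypotheses read
\begin{equation}\label{hyp}
\text{(i)}\quad(1+|a|/M)H^6R^4\le NX^{-\varepsilon},\qquad\text{(ii)}\quad H^{16}R^8\le NX^{-\varepsilon}.
\end{equation}
In both cases $H^6R^4\le NX^{-\varepsilon}$. Note also that $M\ge N^{4/5}$.

For $(q,a)=1$ we have $E(q,a)=\sum_{(m,q)=1}\alpha_mD(q,a\overline m)$. If $q\sim Q$, the number of $m\sim M$ with $m\equiv a\overline b\bmod q$ is $\ll H^{-1}\kappa(a\overline b/q)$. We apply Cauchy's inequality and then drop the condition $(q,a)=1$ by positivity:
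\[
\Delta^2\ll M^2\LL^{k^2-1}\sum_q\psi(q/Q)\sum_{\substack{b\bmod q\\(b,q)=1}}\kappa(a\overline b/q)\,|D(q,b)|^2 .
\]
The constant term of $\kappa$ is handled by Lemma \ref{LS}. Opening the square in the rest, we get
\begin{equation}\label{disp}
\Delta^2\ll M^2\LL^{k^2-1}\bigl(N^2\LL^{-A'}+|U(Q)|+|V(Q)|+|W(Q)|\bigr),
\end{equation}
where
\begin{align*}
U(Q)&=\sum_q\frac{\psi(q/Q)}{\varphi(q)^2}\Bigl|\sum_{(n,q)=1}\beta_n\Bigr|^2\sum_{\substack{b\bmod q\\(b,q)=1}}\kappa_0(a\overline b/q),\\
V(Q)&=\sum_{n,n'}\overline{\beta_n}\beta_{n'}\sum_{(q,nn')=1}\frac{\psi(q/Q)}{\varphi(q)}\kappa_0(a\overline n/q),\\
W(Q)&=\sum_{n,n'}\overline{\beta_n}\beta_{n'}\sum_{\substack{q\mid n'-n\\(q,n)=1}}\psi(q/Q)\kappa_0(a\overline n/q).
\end{align*}
We must show that each of these is smaller than $N^2$ by a power of $X$.

\subsection{Study of $U(Q)$ and $V(Q)$}
The usual bound for Ramanujan sums gives
\begin{equation}\label{U}
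U(Q)\ll R^2X^\eta\sum_{0<|h|\le H}\sum_{q\le3Q}(ah,q)\ll N^2M^{-1}X^\eta .
\end{equation}
For coprime $n\asymp N$ and $q\asymp Q$ we have
\begin{equation}\label{recip}
\frac{a\overline n}q\equiv-\frac{a\overline q}n+\frac a{nq}\bmod1,\qquad \frac a{nq}\ll\frac1H .
\end{equation}
Let $\psi_1(t)$ be $\psi(t)$ or $\psi(t)/t$. Partial summation and Lemma \ref{weil} give
\begin{equation}\label{typeI}
\sum_{n\asymp N}\max_{j\ge1}\Bigl|\sum_{\substack{j\mid q\\(q,n)=1}}\psi_1(q/Q)\kappa_0(a\overline n/q)\Bigr|\ll HN^{3/2}X^\eta .
\end{equation}
In $V(Q)$ we write $q/\varphi(q)=\sum_{j\mid q}\mu^2(j)/\varphi(j)$ and detect $(q,n')=1$ by M\"obius inversion. Then \eqref{typeI} yields
\begin{equation}\label{V}
V(Q)\ll N^{5/2}M^{-1}X^\eta .
\end{equation}

\section{Study of $W(Q)$}

For $n\ne n'$ let $K(n,n')$ be the sum over $q$ in the definition of $W(Q)$, and put $K(n,n)=0$. By \eqref{typeI},
\begin{equation}\label{W0}
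W(Q)=W_0+O(N^{5/2}M^{-1}X^\eta),\qquad W_0=\sum_{n,n'}\overline{\beta_n}\beta_{n'}K(n,n').
\end{equation}
The kernel $K$ is real and $\ll HX^\eta$. Since $\kappa_+-\kappa_0$ is constant, \eqref{typeI} also gives
\begin{equation}\label{K2}
\sum_{n\asymp N}\sum_{n'\sim N}K(n,n')^2\ll HRX^\eta\sum_{n\asymp N}\sum_{(q,n)=1}\psi(q/Q)\kappa_+(a\overline n/q)\ll HN^2X^\eta .
\end{equation}

\subsection{Amplification}
Put
\[
T=X^{\varepsilon/10},\qquad L=HT,\qquad Z=T^{1/126}.
\]
Then $L>3R$, $L>2H$ and $L^6R^4\le NT^{-4}$. Let $\mathcal P$ be the set of primes $\ell\sim L$ not dividing $a$. For each $n\asymp N$, there are $\gg L/\LL$ of them that do not divide $n$. We repeat the sum over $n'$ in $W_0$ once for each such $\ell$, and group the terms according to $\ell n'\bmod n$. Cauchy's inequality, in $n$ and in this residue class, gives
\begin{equation}\label{amp}
|W_0|^2\ll N^2L^{-2}X^\eta\,\mathcal D,
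\end{equation}
where
\[
\mathcal D=\sum_n\psi(n/N)\sum_{\substack{\ell_1,\ell_2\in\mathcal P\\(\ell_1\ell_2,n)=1}}\ \sum_{\ell_1n_1\equiv\ell_2n_2\bmod n}\beta_{n_1}\overline{\beta_{n_2}}K(n,n_1)K(n,n_2).
\]

Write $\ell_1n_1-\ell_2n_2=dn$, so that $|d|\le6L$. If $\ell_2\mid d$, then $\ell_1n_1=\ell_2(n_2+jn)$ with $|j|\le6$. Given $n$, either of the pairs $(\ell_1,n_1)$, $(\ell_2,n_2)$ then leaves $O(X^\eta)$ choices for the other. By \eqref{K2} these terms contribute $O(LHN^2X^\eta)$, and so do those with $\ell_1\mid d$. This disposes in particular of $d=0$ and of $\ell_1=\ell_2$.

Let $\mathcal S$ be the set of $\sigma=(\ell_1,\ell_2,d,r_1,r_2)$ with
\[
\ell_1\ne\ell_2\in\mathcal P,\qquad|d|\le6L,\qquad(d,\ell_1\ell_2)=1,\qquad0<|r_1|,|r_2|\le3R .
\]
Thus $|\mathcal S|\ll L^3R^2$. Given $\sigma$ and $n_1,n_2$, put
\begin{equation}\label{forms}
n=\frac{\ell_1n_1-\ell_2n_2}d,\qquad q_1=\frac{n_1-n}{r_1},\qquad q_2=\frac{n_2-n}{r_2}.
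\end{equation}
We say that $\sigma$ \emph{fits} $n_1,n_2$ if these are positive integers with $(q_1q_2,n)=1$. Three remarks will be used.
\begin{itemize}
\item[(F1)] If $\sigma$ fits, then $(\ell_1\ell_2,n)=1$. Indeed $\ell_1\mid n$ would give $\ell_1\mid n_2$ and then $\ell_1\mid r_2$, and similarly for $\ell_2$.
\item[(F2)] If $\sigma$ fits, then $(n_1,n_2)\mid dr_1$. Indeed this gcd divides $dr_1q_1$ and is coprime to $q_1$.
\item[(F3)] Given $n_1,n_2,\ell_1,\ell_2$, only $O(X^\eta)$ elements $\sigma$ fit, by the divisor bound.
\end{itemize}
Define
\[
F(n_1,n_2)=\sum_{\sigma\text{ fits}}\psi(n/N)\prod_{i=1}^2\psi(q_i/Q)\kappa_0(a\overline n/q_i).
\]
By (F1) and the preceding discussion,
\begin{equation}\label{DF}
\mathcal D\ll N^2L^2T^{-1}X^\eta+X^\eta\sum_{n_1,n_2\sim N}|F(n_1,n_2)| .
\end{equation}

\subsection{The preparation of the variables}
We first remove the pairs with a large common factor, by proving that
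\begin{equation}\label{biggcd}
\sum_{\substack{n_1,n_2\sim N\\(n_1,n_2)>Z}}|F(n_1,n_2)|\ll N^2L^2Z^{-1}X^\eta .
\end{equation}
By (F2), \eqref{recip} and \eqref{lip}, the left side is
\[
\ll\sum_{\sigma\in\mathcal S}\ \sum_{\substack{g\mid dr_1\\g>Z}}\ \sum_{n\asymp N}\ \sum_{q_1,q_2}\kappa_+(-a\overline{q_1}/n)\,\kappa_+(-a\overline{q_2}/n).
\]
Here $q_1,q_2\in[Q/2,5Q/2]$ are coprime to $n$, the integers $n_i=n+r_iq_i$ are multiples of $g$ in $[N,2N]$, and $\ell_1n_1-\ell_2n_2=dn$. Expand both factors in Fourier series. By (F3), the constant term contributes $\ll L^2X^\eta\sum_{g>Z}(N/g)^2$, which is acceptable.

Consider a pair of frequencies $(h_1,h_2)\neq(0,0)$. Since $L>\max(H,3R)$, the integer $b=a(h_1\ell_1r_1+h_2\ell_2r_2)$ is nonzero. Write $n=sn^*$ with $s\mid(r_1r_2)^\infty$ and $(n^*,r_1r_2)=1$. If the inner sum is not empty, then $(n^*,g\ell_1\ell_2)=1$, by (F1) and because $(n,n_1)\mid r_1$.

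Apart from the coprimality to $n$, the pairs $(q_1,q_2)$ form an arithmetic progression with $O(N)$ terms, and the step of $q_1$ divides $g\ell_2r_2$. Split it into $s$ progressions on which $q_1,q_2$ are fixed modulo $s$. Modulo $n^*$ we have $\ell_1r_1q_1\equiv\ell_2r_2q_2$, and so
\[
a(h_1\overline{q_1}+h_2\overline{q_2})\equiv b\,\overline{\ell_1r_1q_1}\bmod n^* .
\]
By Lemma \ref{weil} the inner sum is $\ll s(n^*)^{1/2}(b,n^*)^{1/2}X^\eta$. By \eqref{avg}, the nonzero frequencies contribute in total
\[
\ll L^3R^2H^2N^{3/2}X^\eta\le N^2L^2TX^{-\varepsilon/2+\eta}.
\]
This proves \eqref{biggcd}.

For the other pairs we use Cauchy's inequality. From \eqref{DF} and \eqref{biggcd},
\begin{equation}\label{DV}
\mathcal D\ll N^2L^2Z^{-1}X^\eta+NX^\eta\sum_{g\le Z}\mathcal V_g^{1/2},
\end{equation}
where
\[
\mathcal V_g=\sum_{(n_1,n_2)=g}\psi(n_1/N)\psi(n_2/N)F(n_1,n_2)^2 .
\]
From now on $g\le Z$ is fixed. Our aim is the bound
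\begin{equation}\label{aim}
\mathcal V_g\ll g^{10}N^2L^4T^{-1/9}X^\eta .
\end{equation}

\subsection{Passage to lattices}
Write $n_1=gx$ and $n_2=gy$. Then $(x,y)$ is the bottom row of a unique $\gamma\in\Gamma_\infty\backslash\Gamma$. Let $\mathbf e_1,\mathbf e_2$ be the standard basis of column vectors. To $\sigma$ we attach
\[
\mathbf v_1=\binom{d-\ell_1}{\ell_2},\qquad\mathbf v_2=\binom{-\ell_1}{d+\ell_2},\qquad
\Lambda_i=\ZZ\,\frac g{dr_i}\mathbf v_i+\ZZ\,g\mathbf e_i\quad(i=1,2).
\]
By \eqref{forms}, the images under $\gamma$ of the two generators of $\Lambda_i$ have second coordinates $q_i$ and $n_i$.

Opening the square in $\mathcal V_g$ introduces a second element $\sigma'\in\mathcal S$. We denote its data by $n',q_3,q_4,\Lambda_3,\Lambda_4$, and put
\[
(p_1,\dots,p_4)=(\ell_2,\ell_1,\ell_2',\ell_1'),\qquad(f_1,\dots,f_4)=(dr_1,dr_2,d'r_1',d'r_2').
\]
Then $p_i\nmid af_i$ and $0<|f_i|\le18LR$. The determinant of the generators of $\Lambda_i$ is
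\[
\lambda_i=-g^2p_i/f_i .
\]
The lattice $(f_i/g)\Lambda_i$ has index $p_i|f_i|$ in $\ZZ^2$. Hence $\Lambda_i$ is fixed by the principal congruence subgroup of that level. Let $\omega_0=(\Lambda_1,\dots,\Lambda_4)$, let $\Omega$ be its $\Gamma$-orbit, and let $\Gamma'$ be its stabilizer. These depend on $\sigma$ and $\sigma'$.

Call a lattice in $\mathbb Q^2$ \emph{admissible} if its set of second coordinates is exactly $\ZZ$. A quadruple is admissible if all its members are. An admissible lattice of covolume $|\lambda_i|$ has the form $\Lambda=\ZZ\binom{\lambda_i}0+\ZZ\binom t1$, with $t$ determined modulo $\lambda_i$. We then put
\[
\theta_i(\xi,\Lambda)=(\xi-t)/\lambda_i\in\mathbb R/\ZZ .
\]
When $n,q_1,q_2$ are positive, $\sigma$ fits if and only if $\gamma\Lambda_1$ and $\gamma\Lambda_2$ are admissible. In that case
\begin{equation}\label{phase}
\frac{\overline n}{q_i}\equiv\theta_i(\gamma\infty,\gamma\Lambda_i)+\frac{c_i}{n_1q_i}\bmod1,
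\qquad c_1=1,\quad c_2=\frac{d+\ell_2}{\ell_1}\ll1 .
\end{equation}
To see this, write the images of the generators as
\[
\binom{\tilde q}{q_i}=q_i\binom t1+j\binom{\lambda_i}0,\qquad
\binom{\tilde n}{n_i}=n_i\binom t1+j'\binom{\lambda_i}0 .
\]
Taking determinants gives $jn_i-j'q_i=1$. As $n\equiv n_i\bmod q_i$, we get $\overline n/q_i\equiv j/q_i=(\tilde q/q_i-t)/\lambda_i$. Finally $\tilde q/q_i-\gamma\infty=g\det(\mathbf v_i,\mathbf e_1)/(f_ixq_i)$, and \eqref{phase} follows.

Regard the quantities \eqref{forms} as linear forms in real variables $x,y$, and define
\[
\Psi(x,y/x)=\psi(n_1/N)\psi(n_2/N)\psi(n/N)\psi(n'/N)\prod_{i=1}^4\psi(q_i/Q).
\]
We have arrived at
\begin{equation}\label{Vg}
\mathcal V_g=\sum_{\sigma,\sigma'}\ \sum_{\substack{\gamma\in\Gamma_\infty\backslash\Gamma\\\gamma\omega_0\text{ admissible}}}\Psi(x,y/x)\prod_{i=1}^4\kappa_0\Bigl(a\theta_i(\gamma\infty,\gamma\Lambda_i)+\frac{ac_i}{n_1q_i}\Bigr).
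\end{equation}

\subsection{The zero frequency}
The Fourier expansion of the product in \eqref{Vg} is indexed by $\mathbf h=(h_1,\dots,h_4)$ with $0<|h_i|\le H$. The frequency of $\gamma\infty$ is $a\rho$, where $\rho=\rho(\mathbf h)=\sum_ih_i/\lambda_i$. We claim that
\begin{equation}\label{zero}
\sum_{\sigma,\sigma'}\ \sum_{\gamma\omega_0\text{ admissible}}\Psi(x,y/x)\,\#\{\mathbf h:\rho(\mathbf h)=0\}\ll N^2L^2H^2X^\eta=N^2L^4T^{-2}X^\eta .
\end{equation}
The equation $\rho=0$ reads
\[
\frac{d(h_1r_1\ell_1+h_2r_2\ell_2)}{\ell_1\ell_2}=-\frac{d'(h_3r_1'\ell_1'+h_4r_2'\ell_2')}{\ell_1'\ell_2'} .
\]
Both fractions are in lowest terms, so $\ell_1'\ell_2'=\ell_1\ell_2$. Choose $n_1,n_2,\ell_1,\ell_2,h_1,h_2$. By (F3) there are $O(X^\eta)$ choices for $\sigma,\sigma'$. The equation then determines $h_3$ modulo $\ell_2'>2H$, and hence it determines $h_3$ and $h_4$. This proves \eqref{zero}.

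\subsection{Application of mixing}\label{appl}
In this subsection and the next we assume (i). For admissible $\omega=(\omega_1,\dots,\omega_4)\in\Omega$ put
\[
\Phi_0(\xi,\omega)=\prod_{i=1}^4\kappa_0\bigl(a\theta_i(\xi,\omega_i)\bigr),\qquad
\Phi_+(\xi,\omega)=\prod_{i=1}^4\kappa_+\bigl(a\theta_i(\xi,\omega_i)\bigr).
\]
For other $\omega$ both functions are zero. They have period $g^2p_1p_2p_3p_4\le X$ in $\xi$. Denote their mean values in $\xi$ by $\langle\Phi_0\rangle(\omega)$ and $\langle\Phi_+\rangle(\omega)$. We apply Lemma \ref{key} with
\begin{gather*}
\Phi=\Phi_0-\langle\Phi_0\rangle,\qquad\Phi^*=\Phi_++\langle\Phi_+\rangle,\\
C=N/g,\qquad C_1^2=N(1+|a|/M),\qquad C_2=C/(C_1T).
\end{gather*}
By \eqref{hyp} we have $C_2^2\ge H^6R^4X^\varepsilon/(gT)^2$. Therefore
\begin{equation}\label{sizes}
C_1^2\ge L^6R^4,\qquad C_2^2\ge L^6R^4 .
\end{equation}

Let us check the hypotheses of the lemma. The matrix $\mathsf n(1)$ preserves admissibility and replaces $t$ by $t+1$. So $\Phi$ and $\Phi^*$ have the required invariance, and $\sum_\omega\Phi(\xi,\omega)$ has period $1$ and mean zero. This is (a). Since $|aH/\lambda_i|\ll|a|HR\le C_1^2$, condition (b) follows from \eqref{lip}. Finally $x\partial_x\Psi\ll1$ and $\partial_\zeta\Psi\ll LR\le C_2^2$, which gives (c).

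By \eqref{lip}, deleting the terms $ac_i/(n_1q_i)$ changes the product in \eqref{Vg} by $O(|a|X^{-1}\Phi_+)$. Moreover $|a|\le X^{1-\varepsilon}$ by \eqref{hyp}. The contribution of $\langle\Phi_0\rangle$ is bounded by \eqref{zero}. The two parts of Lemma \ref{key} and Cauchy's inequality now give
\begin{equation}\label{VAB}
\mathcal V_g\ll N^2L^4T^{-2}X^\eta+T^{2-1/9}\Bigl(\sum_{\sigma,\sigma'}\mathcal A\Bigr)^{1/2}\Bigl(\sum_{\sigma,\sigma'}\mathcal B\Bigr)^{1/2}.
\end{equation}

\subsection{Two counting problems}

\begin{lemma}\label{countB}
We have $\sum_{\sigma,\sigma'}\mathcal B\ll C_2^4X^\eta$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma'$ consider the integral quadratic form $\Pi(\mathbf v)=\det(\mathbf v,\gamma\mathbf v)$. Since $\gamma\Lambda_i=\Lambda_i$, it maps $\Lambda_i$ into $\lambda_i\ZZ$. Apply this to the generators, and note that $\mathbf v_1\equiv\mathbf v_0:=\binom{-\ell_1}{\ell_2}\bmod d$. We find
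\[
\ell_2\mid\Pi(\mathbf e_1),\quad\ell_1\mid\Pi(\mathbf e_2),\quad d\mid\Pi(\mathbf v_0),\quad dr_1\mid\Pi(\mathbf v_1),\quad dr_2\mid\Pi(\mathbf v_2),
\]
and likewise for $\sigma'$.

Suppose that none of these values of $\Pi$ is zero. Reading the conditions in order, we see that a given $\gamma$ arises from $O(X^\eta)$ pairs $\sigma,\sigma'$. There are $O(Y^2)$ matrices in $\Gamma$ with $\|\gamma\|\le Y$, so these terms contribute $O(C_2^4X^\eta)$.

Otherwise $\gamma$ has an eigenvector in one of $O(1)$ rational directions determined by $\sigma,\sigma'$. Then $\gamma=\pm(I+j\mathsf N)$ with $j\in\ZZ$, where $\mathsf N\ne0$ is an integral nilpotent matrix depending only on the direction. As $\|\gamma\|\gg1+|j|$, these terms contribute $O(C_2^2|\mathcal S|^2\LL)$. This is acceptable by \eqref{sizes}.
\end{proof}

\begin{lemma}\label{countA}
We have $\sum_{\sigma,\sigma'}\mathcal A\ll g^{24}C_1^4L^8X^\eta$.
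\end{lemma}

\begin{proof}
On $\mathcal R(\gamma)$ we have $|xz+y|\asymp1$, so only $x\ll C_1^2$ occur. The two cosets with $x=0$ have $\operatorname{vol}\mathcal R(\gamma)\ll C_1^2$, and we represent them by $\pm I$. For $x\ne0$ and any $y_0$,
\begin{equation}\label{area}
\sum_{y\equiv y_0\bmod x}\operatorname{vol}\mathcal R(\gamma)\ll C_1^2/|x| .
\end{equation}
In this case we choose the representative $\gamma=\left(\begin{smallmatrix}u&v\\x&y\end{smallmatrix}\right)$ with $|u|\le|x|$. If $\mathcal R(\gamma)$ is not empty, then $\|\gamma\|\ll C_1^2$, and $\gamma z\ll1$ on $\mathcal R(\gamma)$.

Since $\langle\Phi_+\rangle(\omega)\le2X^{-1}\int_0^X\Phi_+(\xi,\omega)\,d\xi$, we have
\begin{equation}\label{AN}
\sum_{\sigma,\sigma'}\mathcal A\ll\sum_\gamma\operatorname{vol}\mathcal R(\gamma)\sup_{|\xi|,|\xi'|\le X}\Bigl(\sum_\sigma\nu(p_1,f_1)\nu(p_2,f_2)\Bigr)^2 .
\end{equation}
Here
\[
\nu(p,f)=\sum_\Lambda\kappa_+\bigl(a\theta(\xi,\Lambda)\bigr)\kappa_+\bigl(a\theta(\xi',\gamma\Lambda)\bigr),
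\]
where $\theta$ is defined with $\lambda=-g^2p/f$. The sum runs over the lattices $\Lambda\subset f^{-1}\ZZ^2$ of covolume $|\lambda|$ such that $\Lambda$ and $\gamma\Lambda$ are admissible. Throughout, $p\in\mathcal P$, $p\nmid f$ and $|f|\le18LR$.

Put $b=af$. A lattice $\Lambda$ in this sum is determined by the integer $ft$ modulo $g^2p$. Let $j$ be an integer congruent to $aft$ modulo $g^2p$ and nearest to $b\xi$. Then $\binom{j/f}a\in\Lambda$ and $\|a\theta(\xi,\Lambda)\|=|b\xi-j|/(g^2p)$. Hence
\[
\kappa_+\bigl(a\theta(\xi,\Lambda)\bigr)\ll\varpi(b\xi-j),\qquad
\varpi(s):=\Bigl(1+\frac H{(1+|s|/(g^2T))^2}\Bigr)\mathbf 1_{|s|\le g^2L}.
\]
The function $\varpi$ does not depend on $p$. It satisfies $\varpi\ll H$ and $\sum_j\varpi(s-j)\ll g^2L$. Since $p\nmid a$, each $j$ comes from at most $g^2$ lattices. In particular $\nu(p,f)\ll g^4HL$. So the cosets with $x=0$ contribute to \eqref{AN}
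\[
\ll g^{16}C_1^2|\mathcal S|^2H^4L^4\ll g^{16}C_1^4L^8,
\]
by \eqref{sizes}.

Now let $x\ne0$. The second coordinate of $\gamma\binom\lambda0$ must be an integer, so $\nu(p,f)=0$ unless $f\mid g^2x$. This leaves $O(X^\eta)$ choices for $d,r_1,r_2$. Attach $j'$ to $(\xi',\gamma\Lambda)$ as $j$ was attached to $(\xi,\Lambda)$. Both $\gamma\binom{j/f}a$ and $\binom{j'/f}a$ lie in $\gamma\Lambda$, so their determinant lies in $\lambda\ZZ$. Therefore $p$ divides the integer
\[
\mathfrak d(j,j')=\det\Bigl(\gamma\binom jb,\binom{j'}b\Bigr)=\frac{(ub-xj')(xj+yb)-b^2}x ,
\]
which has size $X^{O(1)}$. Thus
\[
\sum_p\nu(p,f)\ll g^2\sum_{j,j'}\varpi(b\xi-j)\varpi(b\xi'-j')\,\#\{p\in\mathcal P:p\mid\mathfrak d(j,j')\}.
\]

The terms with $\mathfrak d\ne0$ give $O(g^6L^2X^\eta)$. If $\mathfrak d=0$, then $xj+yb$ is a divisor of $b^2$, and it determines $j$ and $j'$. These terms therefore give $O(g^2LH^2X^\eta)$. They occur only if $yb$ is congruent modulo $x$ to a divisor of $b^2$. Call the class $y\bmod x$ \emph{bad} if this happens for some $f\mid g^2x$ with $|f|\le18LR$. Each such congruence has at most $(b,x)\le|f|(a,x)$ solutions, so there are $O(LR(a,x)X^\eta)$ bad classes.

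It follows that the supremum in \eqref{AN} is $O(g^{24}L^8X^\eta)$ if $y$ is not bad, and $O(g^{24}L^8H^4X^\eta)$ in any case. By \eqref{area}, the cosets with $x\ne0$ contribute
\[
\ll g^{24}L^8C_1^2X^\eta\sum_{0<x\ll C_1^2}\Bigl(1+\frac{H^4LR(a,x)}x\Bigr)\ll g^{24}L^8C_1^2X^\eta\,(C_1^2+H^4LR).
\]
We conclude by \eqref{sizes}.
\end{proof}

Insert the two lemmas in \eqref{VAB} and recall that $C_1C_2T=N/g$. This proves \eqref{aim} under hypothesis (i).

\subsection{Large residues}
Now assume (ii). Expand \eqref{Vg} in Fourier series. By \eqref{zero} we may restrict to $\rho(\mathbf h)\ne0$. Fix $\sigma,\sigma',\mathbf h$ and $x$. The factor $\Psi\prod_ie(ah_ic_i/(n_1q_i))$ has total variation $O(1)$ in $y$. So it suffices to bound sums, over intervals of length $O(x)$, of
\[
\mathcal E(y)=e\Bigl(a\sum_{i=1}^4h_i\theta_i(\gamma\infty,\gamma\Lambda_i)\Bigr),
\]
understood to be $0$ unless $(x,y)=1$ and $\gamma\omega_0$ is admissible.

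Let $f$ be the least common multiple of $|f_1|,\dots,|f_4|$. Put $\mathfrak w=\ell_1\ell_1'f$ and $\mathfrak q=g^2\ell_2\ell_2'\mathfrak w$. The principal congruence subgroup of level $\mathfrak q$ fixes $\omega_0$, and $b=a\mathfrak q\rho$ is a nonzero integer. The matrix $\mathsf n(\mathfrak w)$ also fixes $\omega_0$. For $\Lambda_2,\Lambda_4$ this holds because $p_if_i\mid\mathfrak w$. For $\Lambda_1,\Lambda_3$ it holds because $\mathsf n(\mathfrak w)$ adds multiples of $g\mathbf e_1$ to the generators. Hence $\mathcal E$ has period $\mathfrak wx$.

Write $x=sx^*$ with $s\mid\mathfrak q^\infty$ and $(x^*,\mathfrak q)=1$. Suppose that $\mathcal E(y_0)\ne0$, and let $\gamma_0$ be a corresponding matrix, with top left entry $u_0$. Let $y\equiv y_0\bmod s\mathfrak w$ be coprime to $x^*$. Adding a multiple of $\mathfrak wx$ to $y$, we may assume that $y\equiv y_0\bmod s\mathfrak q$. Choose the top left entry $u$ of $\gamma$ so that $u\equiv u_0\bmod s\mathfrak q$ and $uy\equiv1\bmod x^*$. Then $\gamma\equiv\gamma_0\bmod\mathfrak q$, and so
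\[
\mathcal E(y)=\mathcal E(y_0)\,e\Bigl(\frac{a\rho(u-u_0)}x\Bigr)=\mathcal E(y_0)\,e\Bigl(\frac{b\,\overline{s\mathfrak q}\,(\overline y-u_0)}{x^*}\Bigr).
\]
By Lemma \ref{weil}, each class modulo $s\mathfrak w$ contributes $\ll(x^*)^{1/2}(b,x^*)^{1/2}X^\eta$.

It remains to count the classes that meet the support of $\mathcal E$. If $y$ and $y_0$ are in the support, the integrality of $q_1$ and $q_2$ gives $f_1\mid g\ell_2(y-y_0)$ and $f_2\mid g(d+\ell_2)(y-y_0)$, and likewise for $\sigma'$. Put $m_\sigma=(d+\ell_2,f_2)=(d+\ell_2,r_2)$. Then $f\mid gm_\sigma m_{\sigma'}(y-y_0)$, so there are $O(sgL^2m_\sigma m_{\sigma'})$ classes. Since $d+\ell_2\ne0$, we have $\sum_\sigma m_\sigma\ll L^3R^2X^\eta$.

We sum over $x$ by \eqref{avg}, and then over $\mathbf h,\sigma,\sigma'$. By \eqref{hyp}, the nonzero frequencies contribute
\[
\ll gH^4L^8R^4N^{3/2}X^\eta\le gN^2L^4T^4X^{-\varepsilon/2+\eta}=gN^2L^4T^{-1}X^\eta .
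\]
Thus \eqref{aim} holds under (ii) as well.

\subsection{Conclusion}
By \eqref{DV}, \eqref{aim} and the choice of $Z$,
\[
\mathcal D\ll N^2L^2X^\eta\bigl(Z^{-1}+Z^6T^{-1/18}\bigr)\ll N^2L^2Z^{-1}X^\eta .
\]
So \eqref{amp} gives $W_0\ll N^2Z^{-1/2}X^\eta$. Together with \eqref{U}, \eqref{V}, \eqref{W0} and $M\ge N^{4/5}$, this shows that $U(Q)$, $V(Q)$ and $W(Q)$ are $O(N^2X^{-c})$ for some $c=c(\varepsilon)>0$. By \eqref{disp} we obtain $\Delta^2\ll X^2\LL^{-2A-2}$, and Theorem \ref{main} follows. \qed

\section{Proof of Corollary \ref{cor}}

For $t\ge2$ we have $\tau_2(t-1)=2\,\#\{q\mid t-1:q^2<t\}$, unless $t-1$ is a square. The squares contribute $O(X^{1/2+\eta})$. It therefore suffices to show that
\[
\sum_q\ \sum_{mn>q^2}\alpha_m\beta_n\Bigl(\mathbf 1_{mn\equiv1\bmod q}-\frac{\mathbf 1_{(mn,q)=1}}{\varphi(q)}\Bigr)\ll X\LL^{-A}.
\]

Let $A_1=A+2k$. Cut each of $[M,2M]$ and $[N,2N]$ into $\lceil\LL^{A_1}\rceil$ equal intervals. In the box with lower corner $(m_0,n_0)$, replace the condition $mn>q^2$ by $m_0n_0>q^2$. This affects only terms with $X\le q^2<mn\le q^2+O(X\LL^{-A_1})$.

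Shiu's theorem \cite{Sh} gives
\[
\sum_{t\in I,\ t\equiv1\bmod q}\tau_{2k}(t)\ll\frac{|I|}{\varphi(q)}\LL^{2k-1}
\]
for $1\le q\le2X^{1/2}$ and any interval $I\subset[X,5X]$ of length $\asymp X\LL^{-A_1}$. Hence the replacement costs $O(X\LL^{2k-A_1})=O(X\LL^{-A})$.

The restrictions of $\boldsymbol\beta$ to intervals are uniformly Siegel--Walfisz. Since $0<\delta<1/18$, case (i) of Theorem \ref{main} applies to each box with $a=1$ and $Q=2X^{1/2}$. Using it with $A+2A_1$ in place of $A$ and summing over the $O(\LL^{2A_1})$ boxes completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BC} S. Bettin and V. Chandee, \emph{Trilinear forms with Kloosterman fractions}, Adv. Math. \textbf{328} (2018), 1234--1262.

\bibitem{BFI} E. Bombieri, J. B. Friedlander and H. Iwaniec, \emph{Primes in arithmetic progressions to large moduli}, Acta Math. \textbf{156} (1986), 203--251.

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

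\bibitem{DRZ} A. Dong, N. Robles and D. Zeindler, \emph{Bilinear forms with Kloosterman fractions and applications}, arXiv:2601.00292 (revised version, 2026).

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. \textbf{128} (1997), 23--43.

\bibitem{Fo} \'E. Fouvry, \emph{R\'epartition des suites dans les progressions arithm\'etiques}, Acta Arith. \textbf{41} (1982), 359--382.

\bibitem{FR} \'E. Fouvry and M. Radziwi\l\l, \emph{Another application of Linnik's dispersion method}, arXiv:1812.00562 (2018).

\bibitem{GM} L. Grimmelt and J. Merikoski, \emph{Weighted averages of $\mathrm{SL}_2(\mathbb R)$ automorphic kernel, Part I: non-oscillatory functions}, arXiv:2505.00489 (2025).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

\bibitem{Pa} A. Pascadi, \emph{Sums of Kloosterman fractions and applications}, arXiv:2611.34917 (2026).

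\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem{Se} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. VIII, AMS, 1965, 1--15.

\bibitem{Sh} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem{Wr} T. Wright, \emph{Trilinear Kloosterman fractions II: subdyadic intervals and nearly balanced convolutions}, arXiv:2608.27732 (2026).

\end{thebibliography}

\end{document}
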